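\documentclass[10pt, a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{dummy}{dummy}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{remark}[dummy]{Remark}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\BB{\mathcal B}
\def\JJ{\mathcal J}
\def\OO{\mathcal O}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Supp}{Supp}

\title{Pluricanonical maps of varieties with large fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $m$-canonical map of a smooth complex projective $n$-fold of general type
with generically large algebraic fundamental group is birational for all $m \ge 6n+4$.
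This replaces Koll\'ar's bound $10^n$ by a linear one.
The same bound holds for multiples of a big adjoint bundle $K_X+L$ with $L$ nef.
For compact ball quotients the method gives $m \ge 5$ in every dimension.

\medskip

Keywords: pluricanonical map, large fundamental group, log canonical center
\end{abstract}

\maketitle

\section{Introduction}

Pluricanonical maps of varieties of general type are known to become birational from an index
which depends only on the dimension $n$, by theorems of Hacon and McKernan, Takayama and Tsuji
\cite{HM}, \cite{Ta}, \cite{Ts}. Examples of Esser, Totaro and Wang \cite{ETW} show that
this index grows at least doubly exponentially with $n$.

Koll\'ar discovered that a large fundamental group forces much better behavior.
A smooth projective variety $X$ over $\C$ has \emph{generically large algebraic fundamental group}
if for every positive-dimensional subvariety $Z$ through a very general point, the algebraic
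fundamental group of the normalization of $Z$ has infinite image in that of $X$.
If such an $X$ is of general type, then $P_m(X) \ge 1$ for $m \ge 2$, $P_m(X) \ge 2$ for $m \ge 4$,
and $|mK_X|$ defines a birational map for
\[
m \ge 10^n,
\]
see \cite{Ko93} and \cite[Chapter 16]{Ko95}. This leaves the problem of whether the
dependence on $n$ is really exponential.

The best understood examples are the varieties of maximal Albanese dimension. Following work of
Chen and Hacon \cite{CH}, Jiang, Lahoz and Tirabassi proved that for them $|3K_X|$ is birational \cite{JLT}.
These arguments use the Fourier--Mukai transform and give nothing when $q(X) = 0$.
If $K_X$ is ample, one can turn to results on Fujita's conjecture \cite{AS}, \cite{He}; a linear
bound for freeness was obtained by Han \cite{Han}, and a proof of the freeness conjecture is given in the preprint
\cite{OAI}. Such results depend on the degrees of subvarieties being integers. On a canonical model
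of large index these degrees are only rational numbers. To our knowledge, no subexponential
bound was known in the generality of Koll\'ar's theorem.

In this paper we show that the exponential bound can be replaced by a linear one. If $X$ has generically large
algebraic fundamental group and $L$ is a nef line bundle such that $K_X+L$ is big, then $|m(K_X+L)|$
defines a birational map for
\[
m \ge 6n+4
\]
(Theorem \ref{main}). Varieties of general type correspond to $L = 0$.

Let $N$ be the positive part of $K_X+L$. In Section 2.3 we prove that a $d$-dimensional
log canonical center $F$ of a divisor in the class $\tau N$, passing through a very general point, satisfies
\[
N^d \cdot F \ge \frac{d!}{(\tau+2)^d}
\]
(Proposition \ref{degree}). The reason is that on an \'etale cover with group $G$ the sections which
extend from $F$ span a space whose dimension is a positive multiple of $|G|$. This is the principle behind
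Koll\'ar's non-vanishing theorem. Passing from sections on covers to volumes is in the spirit of the
Severi inequalities of Pardini and Barja \cite{Pa}, \cite{Ba}.

In Section 3.2 we cut log canonical centers down to a point. In the method of \cite{AS}, \cite{Ta} each of the
$n$ possible steps is paid for separately, and with the degree bound above the result is again exponential.
We cut with the basis type divisors of Fujita and Odaka \cite{FO}, and we postpone the choice of the bases
until the whole chain of centers is known. A single monomial valuation then bounds the cost of all steps together
(Proposition \ref{chain}). Here we use bases adapted to two filtrations, as do Abban and Zhuang \cite{AZ},
and Zhuang's way of intersecting minimizing centers \cite{Zh}.

It is natural to hope for a bound independent of $n$. We do not prove this in general
(see Remark \ref{limits}), but we obtain it for ball quotients (Proposition \ref{ball}).

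\section{Log canonical centers and \'etale covers}

\subsection{Generalities on log canonical centers}

We collect the facts on singularities of pairs that we need (see \cite{Ko13}, \cite{La}).
Let $X$ be a smooth projective variety of dimension $n \ge 1$ over $\C$. A \emph{very general subset} of a variety is the complement
of a countable union of proper closed subsets. We abbreviate log canonical to lc.

For a divisorial valuation $v$ we denote by $A(v)$ its log discrepancy with respect to $X$.
An effective $\Q$-divisor $D$ is lc at $x$ if $v(D) \le A(v)$ for all $v$ whose center contains $x$, and klt at $x$ if all these
inequalities are strict. If $D$ is lc at $x$, the valuations giving equality are its \emph{lc places} and their centers
are its \emph{lc centers}. If in addition $D$ is not klt at $x$, then one of the lc centers through $x$ is contained in all the others
\cite[Proposition 1.5]{Ka}. It is called the minimal lc center at $x$. If $D$ is klt at $x$, we take the minimal center to be $X$.

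Let $D_b$, $G_b$ be algebraic families of effective $\Q$-divisors on $X$. The pairs $(b,x)$ such that $D_b$ is
lc at $x$ form a constructible set. On this set the functions
\begin{equation}\label{constr}
\lct_x(D_b; G_b) \in \Q_{\ge 0} \cup \{\infty\}, \qquad \dim (\text{minimal lc center of $D_b$ at $x$})
\end{equation}
take finitely many values, each on a constructible subset. This follows by Noetherian induction from the existence of a
simultaneous log resolution of $D_b+G_b$ and the ideal of $x$ over a dense open subset of any parameter variety.

\begin{lemma}\label{replace}
Let $\Delta$ be an effective $\Q$-divisor, let $t \in \Q_{\ge 0}$, and let $f, g \in \OO_{X,x}$ be non-zero. Assume that
there is a divisorial valuation $v$ whose center contains $x$, with $v(\Delta) \ge A(v)$ and $v(f-g) > 0$.
If $\Delta + t \dv f$ is lc at $x$, then so is $\Delta + t \dv g$.
\end{lemma}
\begin{proof}
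We may assume that $t>0$ and $h = f-g \ne 0$. We use the summation formula for multiplier ideals \cite{Tak}, \cite{JM}:
for an effective $\Q$-divisor $\Delta'$ and non-zero ideals $\mathfrak a$, $\mathfrak b$,
\[
\JJ\bigl(\Delta'; (\mathfrak a + \mathfrak b)^s\bigr) = \sum_{\lambda+\mu = s} \JJ(\Delta'; \mathfrak a^\lambda \mathfrak b^\mu).
\]
For rational $0 < \eta < 1$ the divisor $(1-\eta)(\Delta + t \dv f)$ is klt at $x$. Since $f \in (g,h)$, the formula gives
$\lambda, \mu \ge 0$ with $\lambda + \mu = (1-\eta)t$ such that
\[
(1-\eta)\Delta + \lambda \dv g + \mu \dv h
\]
is klt at $x$. Applying $v$ we find $\mu\, v(h) < \eta A(v)$. Hence $\lambda \to t$ as $\eta \to 0$, and the claim follows in the limit.
\end{proof}

\begin{lemma}\label{refine}
Let $D$ be lc at $x$, let $v$ be an lc place whose center contains $x$, and let $Z$ be the minimal lc center at $x$.
Let $V_1, \dots, V_k$ be finite-dimensional spaces of sections of line bundles. Then there is an lc place $v'$ of $D$ with center $Z$
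such that
\[
v(s) < v(s') \implies v'(s) < v'(s')
\]
whenever $s, s'$ are non-zero elements of the same $V_i$.
\end{lemma}
\begin{proof}
Shrink $X$ around $x$ so that $D$ is lc. Take a crepant dlt model on which $v = \ord_E$ for a prime divisor $E$
\cite[Section 1.4]{Ko13}. Consider the lc centers of this model whose image contains $x$.
By \cite[Theorem 4.40]{Ko13} the minimal ones among them are $\mathbb P^1$-linked, and in particular all have the same image.
This image is $Z$. Hence $E$ contains an lc center $S$ which maps onto $Z$.

If $S = E$ we take $v' = v$. Otherwise, at the generic point of $S$ the boundary is a normal crossing divisor $y_1 \cdots y_r = 0$,
with $E = \{y_1 = 0\}$ and $S = \{y_1 = \dots = y_r = 0\}$. Let $v'$ be the monomial valuation with weights $(q,1,\dots,1)$.
It is an lc place with center $Z$, and
\[
q\,v(s) \le v'(s) \le q\,v(s) + \ord_S\bigl( (s/y_1^{v(s)})|_E \bigr).
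\]
The functions $(s/y_1^{v(s)})|_E$ are non-zero and lie in finitely many finite-dimensional spaces.
So the last term is bounded independently of $s$ and $q$, and any integer $q$ exceeding this bound works.
\end{proof}

\subsection{The positive part and its Seshadri constants}

From now on $X$ has generically large algebraic fundamental group, $L$ is a nef line bundle on $X$, and
\[
M = K_X + L
\]
is big. These assumptions, and the rational maps that we study, are unchanged if we replace $X$ by a higher smooth model and
$L$ by its pull-back.

For small rational $\eta > 0$ the divisor $L + \eta M$ is $\Q$-linearly equivalent to a big klt boundary $\Delta$, and
$K_X + \Delta \sim_\Q (1+\eta)M$. By \cite{BCHM} the pair $(X,\Delta)$ has a log canonical model $\overline X$.
After blowing up we may therefore assume that there is a birational morphism $X \to \overline X$ and that
\[
M = N + R.
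\]
Here $N$ is the pull-back of an ample $\Q$-divisor on $\overline X$, while $R$ is effective, exceptional over $\overline X$, and has simple normal
crossing support. We also fix a decomposition
\[
N \sim_\Q A_0 + B_0
\]
with $A_0$ ample and $B_0$ effective. Let $X^\circ$ be the complement of the union of $\Supp(R+B_0)$ and the exceptional locus of $X \to \overline X$.

By a \emph{cover} we mean a connected finite \'etale Galois cover $p \colon Y \to X$. Its group is denoted by $G$,
and pull-backs of divisors keep their names. Let $\overline Y$ be the normalization of $\overline X$ in $Y$. The morphism $Y \to \overline Y$
is an isomorphism on $p^{-1}(X^\circ)$ and contracts $R$. Therefore
\begin{equation}\label{fixed}
H^0(Y, kM) = H^0(Y, kN) \quad \text{for sufficiently divisible $k > 0$}.
\end{equation}

The Seshadri constant $\eps(N;y)$ is the largest $\rho$ such that $N - \rho E_y$ is nef on the blow-up of $y$,
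where $E_y$ is the exceptional divisor. If $y$ lies over $X^\circ$ and $\eps(N;y) > \rho$, then $kN$ separates jets of order
$\lfloor k\rho \rfloor$ at $y$ for all large and divisible $k$. This is \cite[Theorem 5.1.17]{La}, applied on $\overline Y$.

The next lemma goes back to Koll\'ar \cite{Ko93}; see also \cite{DD}.

\begin{lemma}\label{seshadri}
There is a very general subset $U \subset X^\circ$ with the following property. For every $\rho > 0$ there is a cover $p \colon Y \to X$ such that
$\eps(N;y) > \rho$ for all $y \in p^{-1}(U)$.
\end{lemma}
\begin{proof}
We use \cite[Theorem 3.1]{EKL}: if $N$ is nef and $N^r \cdot Z \ge (r\alpha)^r$ for all subvarieties $Z$ of dimension $r \ge 1$
which meet some very general subset, then $\eps(N;y) \ge \alpha$ at very general points $y$.

Let $U_0 \subset X^\circ$ be a very general subset as in the definition of a generically large group. Fix an integer $\alpha \ge 1$.
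If $Z$ meets $U_0$ and has dimension $r$, then $N^r \cdot Z \ge A_0^r \cdot Z \ge \delta$ for a constant $\delta > 0$.
In particular those $Z$ with $N^r \cdot Z \le (n\alpha)^n$ form a bounded family. We can stratify this family so that over each stratum it has a
simultaneous resolution. Thus the images in $\pi_1(X)$ of the fundamental groups of the resolutions fall into finitely many conjugacy classes.
Each of these subgroups has infinite image in the profinite completion. Choose a finite quotient $G$ of $\pi_1(X)$ in which
all of them have images of order at least $(n\alpha)^n/\delta$, and let $Y$ be the corresponding cover.

Let $Z' \subset Y$ be a subvariety of dimension $r \ge 1$ meeting $p^{-1}(U_0)$. Either $p(Z')$ has degree greater than $(n\alpha)^n$,
or $Z' \to p(Z')$ has degree at least $(n\alpha)^n/\delta$. In both cases $N^r \cdot Z' \ge (r\alpha)^r$.
So $\eps(N;y) \ge \alpha$ outside countably many proper closed subsets of $Y$. We obtain $U$ by removing their images from $U_0$, for all $\alpha$.
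\end{proof}

We fix such a set $U$. If a subvariety $F$ meets $U$, then $F \cap U$ is very general in $F$, so it meets every non-empty open subset of $F$.

\subsection{Degrees of log canonical centers}

We say that a subvariety $F \subsetneq X$ is a \emph{center of level $\tau$} if there is an effective $\Q$-divisor $D \sim_\Q \tau N$ which is lc at the
generic point of $F$ and has $F$ as an lc center. We regard $X$ itself as a center of level $0$.

\begin{lemma}\label{sections}
Let $F$ be a center of level $\tau$ and dimension $d \ge 1$ which meets $U$, and put $m = \lfloor \tau \rfloor + 2$.
Then for every cover $p \colon Y \to X$ the restriction of $H^0(Y, mM)$ to $p^{-1}(F)$ has dimension at least $|G|$.
\end{lemma}
\begin{proof}
We first construct a smooth projective variety $E$, a surjection $g \colon E \to F$ and a line bundle $P$ on $E$ with three properties.

\begin{enumerate}
\item[(a)] We have $P \sim_\Q K_E + \Theta + H + \sigma g^*N$. Here $\sigma > 0$, $H$ is nef and big, and $\Theta$ has simple normal crossing support
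and coefficients in $[0,1)$.
\item[(b)] The restriction of $P$ to a general fiber of $g$ has a non-zero section.
\item[(c)] For every cover, the restriction of $H^0(Y,mM)$ to $p^{-1}(F)$ has dimension at least $h^0(E_Y, P)$, where $E_Y = E \times_X Y$.
\end{enumerate}

If $F = X$, we take $E = X$ and $P = 2M - \lfloor R \rfloor = K_X + \{R\} + L + N$.

Otherwise we use tie-breaking. Let $f \colon X' \to X$ be a projective log resolution of $D + R + B_0$ and of the ideal $I_F$,
on which some lc place with center $F$ appears as a divisor. Let $E_j$ be the components of the resulting normal crossing divisor. Write
\[
K_{X'} + \sum (1-a_j) E_j = f^*(K_X + D), \qquad f^*D = \sum w_j E_j, \qquad I_F \cdot \OO_{X'} = \OO(-\Sigma).
\]
Let $J$ be the set of $j$ with $f(E_j) \supset F$. For $j \in J$ we have $a_j \ge 0$, and $a_j = 0$ implies $w_j > 0$.
Moreover, for $j \in J$ the divisor $E_j$ does not occur in $f^*(R+B_0)$, and it occurs in $\Sigma$ exactly when $f(E_j) = F$.

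Fix a rational $c > 0$ such that $f^*A_0 - 2c\Sigma$ is nef. There is a non-empty open set of positive vectors $(\beta_j)$, with $0$ in its closure,
for which $A' = f^*A_0 - c\Sigma - \sum \beta_j E_j$ is ample. Then
\[
f^*N \sim_\Q A' + \sum b_j E_j, \qquad \text{where } \sum b_j E_j = f^*B_0 + c\Sigma + \sum \beta_j E_j.
\]
Choose the $\beta_j$ rational, small and general. Then the maximum $\kappa$ of $b_j/w_j$ over those $j \in J$ with $a_j = 0$ is attained
at a single divisor $E$, and $f(E) = F$. For a small rational $\eta > 0$ put
\[
\Delta = \sum \bigl(1 - a_j + \eta(b_j - \kappa w_j)\bigr) E_j + (m-1) f^*R.
\]
The coefficient of $E$ in $\Delta$ is $1$, the other coefficients with $j \in J$ are less than $1$, and only $f$-exceptional divisors
have negative coefficients. The divisor $M' = f^*(mM) - \lfloor \Delta \rfloor$ satisfies
\begin{equation}\label{adjoint}
M' \sim_\Q K_{X'} + \{\Delta\} + \eta A' + f^*L + \sigma f^*N, \qquad \sigma = m - 1 - (1-\eta\kappa)\tau - \eta.
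\end{equation}
Since $m - 1 > \tau$, we have $\sigma > 0$ for small $\eta$.

Put $P = (M'+E)|_E$ and $g = f|_E$. Property (a) follows from (\ref{adjoint}) by adjunction. Now write
\[
M' + E = f^*(mM) + Q, \qquad Q = E - \lfloor \Delta \rfloor.
\]
The divisor $Q$ does not contain $E$, its positive part is $f$-exceptional, and the image of its negative part does not contain $F$.
This gives (b). By Kawamata--Viehweg vanishing $H^1(X' \times_X Y, M') = 0$, so every section of $P$ on $E_Y$ lifts to a section of $M'+E$.
By the properties of $Q$, such a lift comes from a section of $mM$ on $Y$. If the latter vanishes on $p^{-1}(F)$, then the lift vanishes on $E_Y$.
This gives (c).

\medskip

By (a) and Kawamata--Viehweg vanishing, for every cover
\begin{equation}\label{mult}
h^0(E_Y, P) = \chi(E_Y, P) = |G| \cdot \chi(E,P).
\end{equation}
It remains to find one cover for which this number is not zero. Indeed, the integer $\chi(E,P)$ is then at least $1$, and the lemma follows
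from (c) and (\ref{mult}).

Take the cover given by Lemma \ref{seshadri} for $\rho = d/\sigma$. Choose a smooth point $x$ of $F$ which lies in $U$, such that (b) holds over $x$
and such that $E$ and all strata of $\Theta$ are smooth over a neighborhood of $x$ in $F$. Let $y$ lie over $x$, and let $\Phi \subset E_Y$ be the fiber over $y$.
It is smooth of codimension $d$. Let $b \colon \widehat E \to E_Y$ be its blow-up, with exceptional divisor $\Xi$. Then
\[
b^*P - \Xi \sim_\Q K_{\widehat E} + b^*\Theta + b^*H + (\sigma N - d\, \Xi).
\]
The last summand is nef, since it is pulled back from the blow-up of $Y$ at $y$. So $H^1(\widehat E, b^*P - \Xi) = 0$, and
$H^0(E_Y,P)$ surjects onto $H^0(\Phi, P) \ne 0$.
\end{proof}

\begin{proposition}\label{degree}
If $F$ is a center of level $\tau$ and dimension $d \ge 1$ which meets $U$, then
\[
N^d \cdot F \ge \frac{d!}{(\tau+2)^d}.
\]
\end{proposition}
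\begin{proof}
Put $m = \lfloor \tau \rfloor + 2$ and fix a rational $\theta > 0$. Take the cover given by Lemma \ref{seshadri} for $\rho = d/\theta$.
The components of $p^{-1}(F)$ all have the same degree $r$ over $F$, and there are $|G|/r$ of them.
By Lemma \ref{sections} the restriction of $H^0(Y,mM)$ to some component $F'$ has dimension at least $r$.

Choose a smooth point $y$ of $F'$ lying over $U$, and local coordinates on $F'$ at $y$. For a section $s$ which does not vanish identically on $F'$,
let $\nu(s) \in \Z_{\ge 0}^d$ be the smallest exponent in the Taylor expansion of $s|_{F'}$, for the degree-lexicographic order.
The function $\nu$ is additive on products, and sections with distinct values of $\nu$ are linearly independent on $F'$.

There are $s_1, \dots, s_r \in H^0(Y,mM)$ with distinct values of $\nu$. For large and divisible $k$ the bundle $k\theta N$
separates jets of order $kd$ at $y$. So for each $\alpha \in \{0, \dots, k-1\}^d$ it has a section $u_\alpha$ with $\nu(u_\alpha) = \alpha$.
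By (\ref{fixed}) the products $s_i^k u_\alpha$ are sections of $k(m+\theta)N$, and their values $k\nu(s_i) + \alpha$ are pairwise distinct. Hence
\[
r k^d \le h^0\bigl(F', k(m+\theta)N\bigr) = \frac{(m+\theta)^d \, r \, (N^d \cdot F)}{d!}\, k^d + o(k^d).
\]
Let $k \to \infty$ and then $\theta \to 0$. Since $m \le \tau+2$, the result follows.
\end{proof}

\section{Pluricanonical maps}

\subsection{Adapted bases}

Let $V \subset H^0(X,kN)$ be a subspace of dimension $r > 0$. To a basis $\BB$ of $V$ we attach the divisor
\[
D_\BB = \frac{1}{kr} \sum_{s \in \BB} \dv s \sim_\Q N.
\]
A basis is \emph{adapted} to a filtration of $V$ if each term of the filtration is spanned by a subset of the basis.
Any two filtrations have a common adapted basis \cite[Lemma 3.1]{AZ}.

A valuation $v$ defines the filtration by the subspaces $\{s : v(s) \ge \lambda\}$. Every basis adapted to $v$ maximizes
$v(D_\BB)$ among all bases of $V$. If $v$ and $v'$ are related as in Lemma \ref{refine}, then a basis adapted to $v'$ is also adapted to $v$.

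\begin{lemma}\label{count}
Assume that $V$ restricts injectively to a subvariety $F$ of dimension $d \ge 1$. Let $w$ be the monomial valuation on $F$ with weights $c_1, \dots, c_d > 0$
in some local coordinates at a smooth point. If $\BB$ is adapted to the filtration by the values $w(s|_F)$, then
\[
w(D_\BB|_F) \ge \frac{d}{d+1} \Bigl( c_1 \cdots c_d \, \frac{d!\, r}{k^d} \Bigr)^{1/d} - \frac{c_1 + \dots + c_d}{k}.
\]
\end{lemma}
\begin{proof}
The number of $s \in \BB$ with $w(s|_F) \le \lambda$ is at most the number of monomials of weight at most $\lambda$. The latter is at most
\[
\frac{(\lambda + c_1 + \dots + c_d)^d}{d!\, c_1 \cdots c_d}.
\]
So the $i$-th smallest value of $w$ on $\BB$ is at least $(d!\, c_1 \cdots c_d \, i)^{1/d} - (c_1 + \dots + c_d)$.
Now use $\sum_{i=1}^r i^{1/d} \ge \frac{d}{d+1} r^{1+1/d}$.
\end{proof}

\subsection{Chains of centers}

By a \emph{correspondence} we mean an irreducible locally closed subset $\Gamma \subset X \times X$ of dimension $n$,
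disjoint from the diagonal, such that both projections have finite fibers. It will consist of pairs of points that a linear system fails to separate.

\begin{proposition}\label{chain}
Let $\Gamma$ be a correspondence, let $c_1, \dots, c_n$ be positive rational numbers, and let $\eps > 0$. Then there are subvarieties
\[
X = F_0 \supsetneq F_1 \supsetneq \dots \supsetneq F_\ell = \{x\}
\]
of dimensions $d_j$, all meeting $U$, and rational numbers $t_0, \dots, t_{\ell-1} \ge 0$ with the following properties.
Here $\tau_j = t_0 + \dots + t_{j-1}$.

1. Each $F_j$ is a center of level $\tau_j$.

2. We have
\begin{equation}\label{budget}
\sum_{j=0}^{\ell-1} t_j \, \frac{d_j}{d_j+1} \bigl( c_1 \cdots c_{d_j} \, (N^{d_j} \cdot F_j) \bigr)^{1/d_j} \le (1+\eps)(c_1 + \dots + c_n).
\end{equation}

3. There are a point $y$ with $(x,y) \in \Gamma$ and an effective divisor $D \sim_\Q \tau_\ell N$ such that $D$ is lc at $x$ and has $\{x\}$ as an lc center.
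Moreover $u(D) \ge A(u)$ for a divisorial valuation $u$ whose center contains $y$ but not $x$.
\end{proposition}

\begin{proof}
{\bf The inductive data.} At stage $i$ we will have constructed:
\begin{itemize}
\item subvarieties $F_0 \supsetneq \dots \supsetneq F_i$ meeting $U$;
\item divisorial valuations $v_1, \dots, v_i$ with centers $F_1, \dots, F_i$;
\item numbers $t_j$ and subspaces $V_j \subset H^0(X,k_jN)$ for $j < i$;
\item a non-empty open subset $\Omega_i \subset F_i$ along which $F_0, \dots, F_i$ are smooth.
\end{itemize}
Call a collection of bases $\BB_0, \dots, \BB_{i-1}$ of $V_0, \dots, V_{i-1}$ \emph{$i$-admissible} if all of them are adapted to $v_i$.
We require that for every $i$-admissible collection:
\begin{enumerate}
\item[(A)] the divisor $\sum_{j<i} t_j D_{\BB_j}$ is lc at all points of $\Omega_i$;
\item[(B)] $v_h\bigl(\sum_{j<h} t_j D_{\BB_j}\bigr) = A(v_h)$ for $1 \le h \le i$.
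\end{enumerate}
At stage $0$ we take for $\Omega_0$ a non-empty open subset of $X$ contained in the image of $\Gamma$ under the first projection.

\medskip

{\bf The inductive step.} Assume $d_i > 0$. Choose $V_i \subset H^0(X,k_iN)$ mapping isomorphically onto the restriction of $H^0(X,k_iN)$ to $F_i$.
Since $F_i$ maps birationally onto its image in $\overline X$, the dimension of $V_i$ is asymptotic to $(N^{d_i} \cdot F_i) k_i^{d_i}/d_i!$.
We take $k_i$ so large and divisible that $\dim V_i \ge 2$ and the lower bound in Lemma \ref{count} is at least
\begin{equation}\label{Si}
S_i = \frac{1}{1+\eps} \cdot \frac{d_i}{d_i+1} \bigl( c_1 \cdots c_{d_i} \, (N^{d_i} \cdot F_i) \bigr)^{1/d_i}.
\end{equation}
That bound does not depend on the point or on the coordinates, which will be chosen later.

For $z \in \Omega_i$ consider
\[
t(z) = \min \, \lct_z \Bigl( \sum_{j<i} t_j D_{\BB_j} ; D_{\BB_i} \Bigr).
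\]
The minimum is over all $i$-admissible collections and all bases $\BB_i$ of $V_i$.
By (\ref{constr}) it exists and is a constructible function of $z$. It is finite, because some non-zero element of $V_i$ vanishes at $z$.
Let $t_i$ be its value on a dense open subset $\Omega_i' \subset \Omega_i$.

We call the divisors $\sum_{j \le i} t_j D_{\BB_j}$, with bases as above, the \emph{candidates} of stage $i$. All of them are lc at all points of $\Omega_i'$.
By (B) their minimal lc centers at these points lie in $F_i$. For $z \in \Omega_i'$ let $e(z)$ be the least dimension of the minimal lc center of a
candidate at $z$. A candidate which computes $t(z)$ has an lc center through $z$ inside $\Supp D_{\BB_i}$, and this support does not contain $F_i$.
Hence $e(z) < d_i$. By (\ref{constr}) we may shrink $\Omega_i'$ so that $e(z)$ is a constant $d_{i+1}$ on it.

The projections of $\Gamma$ have finite fibers, and $\dim (F_i \setminus \Omega_i') < d_i$. So there is a dense open subset $\Omega_i'' \subset \Omega_i'$ such that
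\begin{equation}\label{partner}
z \in \Omega_i'', \quad (z,y) \in \Gamma, \quad y \in F_i \quad \implies \quad y \in \Omega_i'.
\end{equation}

Choose $z \in \Omega_i'' \cap U$ and a candidate $D^+$ whose minimal lc center at $z$ has dimension $d_{i+1}$. Let $F_{i+1}$ be this center.
If $i = 0$, let $v_1$ be any lc place of $D^+$ with center $F_1$. If $i > 0$, then $v_i$ is an lc place of $D^+$, and we let $v_{i+1}$ be given by
Lemma \ref{refine} for $v_i$ and the spaces $V_0, \dots, V_{i-1}$. Finally, let $\Omega_{i+1}$ be the intersection of $\Omega_i''$ with the smooth locus of $F_{i+1}$.

The first $i$ bases of an $(i+1)$-admissible collection form an $i$-admissible collection.
So the divisor $D$ of an $(i+1)$-admissible collection is a candidate of stage $i$. This gives (A), and it gives (B) for $h \le i$.
Since the bases are adapted to $v_{i+1}$, we have
\[
v_{i+1}(D) \ge v_{i+1}(D^+) = A(v_{i+1}).
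\]
Equality holds because $D$ is lc at $z$. This is (B) for $h = i+1$.

The process stops when $F_\ell$ is a point $x$. Then $x$ lies in $U$ and in all the sets $\Omega_i''$. The first claim follows from (A) and (B).

\medskip

{\bf The second claim.} All $F_j$ are smooth at $x$. Choose local coordinates $z_1, \dots, z_n$ at $x$ such that
\[
F_j = \{ z_{d_j+1} = \dots = z_n = 0 \}.
\]
Let $w$ be the monomial valuation on $X$ with weights $c_1, \dots, c_n$, so that $A(w) = c_1 + \dots + c_n$.
Let $w_j$ be the monomial valuation on $F_j$ with weights $c_1, \dots, c_{d_j}$.

Choose the basis $\BB_j$ of $V_j$ adapted both to $v_\ell$ and to the filtration by $w_j(s|_{F_j})$.
This collection is $\ell$-admissible, so $\sum t_j D_{\BB_j}$ is lc at $x$. Near $x$ write $D_{\BB_j} = q_j \dv f_j$ with $f_j \in \OO_{X,x}$ and $q_j \in \Q_{>0}$.
By Lemma \ref{count},
\[
q_j \, w_j(f_j|_{F_j}) \ge S_j.
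\]
The valuation ideals of $w_j$ are generated by monomials. Hence there are $g_j \in \OO_{X,x}$ with
\[
g_j|_{F_j} = f_j|_{F_j}, \qquad w(g_j) \ge w_j(f_j|_{F_j}).
\]
In particular $g_0 = f_0$.

We replace $f_j$ by $g_j$ for $j = \ell-1, \ell-2, \dots, 1$, in this order. When $f_j$ is replaced, the terms with smaller indices have not yet been changed.
So by (B) the value of $v_j$ on the sum of the other terms is at least $A(v_j)$. Also $v_j(f_j - g_j) > 0$, since the center of $v_j$ is $F_j$.
By Lemma \ref{replace} the divisor remains lc at $x$. Thus $\sum t_j q_j \dv g_j$ is lc at $x$, and
\[
\sum t_j S_j \le \sum t_j q_j \, w(g_j) \le A(w).
\]
In view of (\ref{Si}) this is (\ref{budget}).

\medskip

{\bf The third claim.} Since $x \in \Omega_0$, there is a point $y \ne x$ with $(x,y) \in \Gamma$. Let $i < \ell$ be the largest index with $y \in F_i$.
By (\ref{partner}) we have $y \in \Omega_i'$. So some candidate of stage $i$ has an lc place $u$ whose center $Z$ contains $y$ and has dimension $d_{i+1}$.

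Choose each $\BB_j$ adapted to both $v_\ell$ and $u$, and put
\[
D = \sum_{j<\ell} t_j D_{\BB_j}, \qquad D' = \sum_{j \le i} t_j D_{\BB_j}.
\]
By (A) and (B) the divisor $D$ is lc at $x$ and has $\{x\}$ as an lc center. Since the bases are adapted to $u$, we have $u(D) \ge u(D') \ge A(u)$.

Suppose that $x \in Z$. The divisor $D'$ is a candidate of stage $i$, and both $Z$ and $F_{i+1}$ are lc centers of $D'$ through $x$.
As $x \in \Omega_i'$, the minimal lc center of $D'$ at $x$ has dimension at least $d_{i+1}$. It is contained in $Z$ and in $F_{i+1}$, so it is equal to both.
This is impossible, because $y \in Z \setminus F_{i+1}$.
\end{proof}

\subsection{Birationality}

\begin{lemma}\label{criterion}
Let $m$ be a positive integer. Assume that for every correspondence $\Gamma$ there is a chain as in Proposition \ref{chain} with $\tau_\ell < m-1$.
Then $|mM|$ defines a birational map.
\end{lemma}
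\begin{proof}
Suppose not. We claim that there is a correspondence $\Gamma$ such that for $(x,y) \in \Gamma$ every section of $mM$ vanishing at $y$ also vanishes at $x$.
If $|mM|$ is empty, any correspondence will do. Otherwise restrict the map given by $|mM|$ to an open set, disjoint from the base locus, on which it is
smooth over its image. The fiber square of this map has a component, different from the diagonal, which dominates both factors.
Cutting it by general hyperplanes to dimension $n$ and shrinking gives $\Gamma$.

Take $x$, $y$, $D$ and $u$ from Proposition \ref{chain}(3). Let $Z$ be the center of $u$, and let $v$ be an lc place of $D$ with center $x$.
Choose $q$ such that $\OO(qA_0) \otimes I_{Z \cup \{x\}}$ is globally generated, and let $H$ be the divisor of a general section of this sheaf. Put
\[
D_1 = (1-\eta) D + \eta'(H + qB_0) + (m-1)R.
\]
We first choose a rational $0 < \eta' < 1$ with $\tau_\ell + \eta' q < m-1$. Since $u(H) > 0$ and $v(H) > 0$, we can then choose a rational $\eta > 0$ so small that
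$u(D_1) \ge A(u)$ and $v(D_1) \ge A(v)$.

The point $x$ lies in $X^\circ$ and not in $Z$. By Bertini's theorem $D_1$ is klt on a punctured neighborhood of $x$.
So the zero locus of the multiplier ideal $\JJ(D_1)$ contains $y$ and has $x$ as an isolated point. The divisor
\[
mM - K_X - D_1 \sim_\Q L + \bigl( m - 1 - (1-\eta)\tau_\ell - \eta' q \bigr) N
\]
is nef and big, so $H^1(X, \OO(mM) \otimes \JJ(D_1)) = 0$ by Nadel vanishing \cite[Theorem 9.4.8]{La}.
Hence some section of $mM$ vanishes at $y$ and not at $x$, a contradiction.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a smooth complex projective variety of dimension $n \ge 1$ with generically large algebraic fundamental group.
Let $L$ be a nef line bundle such that $K_X + L$ is big. Then $|m(K_X+L)|$ defines a birational map for every integer
\[
m \ge 2e(n+1) - 1,
\]
where $e = 2.718\ldots$, and hence for every $m \ge 6n+4$. In particular, if $X$ is of general type, then $|mK_X|$ defines a birational map for $m \ge 6n+4$.
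\end{theorem}
\begin{proof}
Let $\Gamma$ be a correspondence. Apply Proposition \ref{chain} with $c_i = 1/i$, and put
\[
H_n = 1 + \frac12 + \dots + \frac1n, \qquad \xi_j = \frac{t_j}{\tau_j + 2}.
\]
By Proposition \ref{degree},
\[
\bigl( c_1 \cdots c_{d_j} \, (N^{d_j} \cdot F_j) \bigr)^{1/d_j} = \Bigl( \frac{N^{d_j} \cdot F_j}{d_j!} \Bigr)^{1/d_j} \ge \frac{1}{\tau_j+2}.
\]
So (\ref{budget}) gives
\begin{equation}\label{harmonic}
\sum_{j<\ell} \frac{d_j}{d_j+1}\, \xi_j \le (1+\eps) H_n.
\end{equation}

The inequality $\log a \le a - 1$, with $a = \frac{d}{d+1}(1+\xi)$, reads
\[
\log(1+\xi) \le \frac{d}{d+1}\, \xi + \gamma_d, \qquad \gamma_d = \log\Bigl(1 + \frac1d\Bigr) - \frac{1}{d+1}.
\]
The numbers $\gamma_d$ are positive, and
\[
\gamma_1 + \dots + \gamma_n = \log(n+1) + 1 - H_n - \frac{1}{n+1}.
\]
The dimensions $d_j$ are distinct and $\tau_{j+1} + 2 = (\tau_j+2)(1+\xi_j)$. Therefore (\ref{harmonic}) implies
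\[
\log \frac{\tau_\ell + 2}{2} = \sum_{j<\ell} \log(1+\xi_j) \le \log(n+1) + 1 + \eps H_n - \frac{1}{n+1}.
\]
Choosing $\eps < 1/((n+1)H_n)$ we get $\tau_\ell < 2e(n+1) - 2 \le m-1$, and Lemma \ref{criterion} applies.
Finally, $2e < 5.5$ gives $2e(n+1) - 1 < 6n+4$.
\end{proof}

\begin{remark}\label{limits}
We do not know whether the bound in Theorem \ref{main} must grow with $n$. The loss in our argument comes from the factor $(\tau+2)^{-d}$ in
Proposition \ref{degree} and from the divergence of the harmonic series. The proof uses finite covers, so it does not treat varieties for
which only the topological fundamental group is generically large.
\end{remark}

Better degree bounds remove the dependence on the dimension.

\begin{proposition}\label{ball}
Let $X$ be a compact quotient of the unit ball in $\C^n$ by a torsion-free lattice. Then $|mK_X|$ defines a birational map for all $m \ge 5$.
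\end{proposition}
\begin{proof}
The ball contains no compact subvarieties of positive dimension and the lattice is residually finite, so our standing assumptions hold with $L = 0$ and $N = K_X$.
Since the holomorphic sectional curvature is constant,
\[
c(T_X) = \Bigl( 1 - \frac{K_X}{n+1} \Bigr)^{n+1}
\]
in rational cohomology. The sum of the $d$-th powers of the Chern roots is an integral class, and by this formula it equals $(-K_X)^d/(n+1)^{d-1}$.
As $K_X$ is ample, it follows that
\[
K_X^d \cdot F \ge (n+1)^{d-1}
\]
for every subvariety $F$ of dimension $d \ge 1$.

Apply Proposition \ref{chain} with $c_1 = 1$ and $c_2 = \dots = c_n = 1/(n+1)$. Since $d_j/(d_j+1) \ge 1/2$, inequality (\ref{budget}) gives
\[
\frac{\tau_\ell}{2} \le (1+\eps) \frac{2n}{n+1}.
\]
Thus $\tau_\ell < 4$ for small $\eps$, and we conclude by Lemma \ref{criterion}.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[AZ]{AZ} H. Abban, Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi 10 (2022).

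\bibitem[AS]{AS} U. Angehrn, Y.-T. Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. 122 (1995).

\bibitem[Ba]{Ba} M. \'A. Barja, \emph{Generalized Clifford--Severi inequality and the volume of irregular varieties}, Duke Math. J. 164 (2015).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[CH]{CH} J. A. Chen, C. Hacon, \emph{Linear series of irregular varieties}, in: Algebraic geometry in East Asia (Kyoto, 2001), World Scientific, 2002.

\bibitem[DD]{DD} G. Di Cerbo, L. F. Di Cerbo, \emph{On Seshadri constants of varieties with large fundamental group}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 19 (2019).

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

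\bibitem[ETW]{ETW} L. Esser, B. Totaro, C. Wang, \emph{Varieties of general type with doubly exponential asymptotics}, Trans. Amer. Math. Soc. Ser. B 10 (2023).

\bibitem[FO]{FO} K. Fujita, Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).

\bibitem[HM]{HM} C. Hacon, J. McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. 166 (2006).

\bibitem[Han]{Han} J. Han, \emph{A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.

\bibitem[He]{He} S. Helmke, \emph{On Fujita's conjecture}, Duke Math. J. 88 (1997).

\bibitem[JLT]{JLT} Z. Jiang, M. Lahoz, S. Tirabassi, \emph{On the Iitaka fibration of varieties of maximal Albanese dimension}, Int. Math. Res. Not. (2013).

\bibitem[JM]{JM} S.-Y. Jow, E. Miller, \emph{Multiplier ideals of sums via cellular resolutions}, Math. Res. Lett. 15 (2008).

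\bibitem[Ka]{Ka} Y. Kawamata, \emph{On Fujita's freeness conjecture for 3-folds and 4-folds}, Math. Ann. 308 (1997).

\bibitem[Ko93]{Ko93} J. Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. 113 (1993).

\bibitem[Ko95]{Ko95} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem[Ko13]{Ko13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[OAI]{OAI} OpenAI, \emph{Fujita's freeness conjecture}, preprint, 2026, {\tt github.com/openai/math}.

\bibitem[Pa]{Pa} R. Pardini, \emph{The Severi inequality $K^2 \ge 4\chi$ for surfaces of maximal Albanese dimension}, Invent. Math. 159 (2005).

\bibitem[Tak]{Tak} S. Takagi, \emph{Formulas for multiplier ideals on singular varieties}, Amer. J. Math. 128 (2006).

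\bibitem[Ta]{Ta} S. Takayama, \emph{Pluricanonical systems on algebraic varieties of general type}, Invent. Math. 165 (2006).

\bibitem[Ts]{Ts} H. Tsuji, \emph{Pluricanonical systems of projective varieties of general type I, II}, Osaka J. Math. 43 (2006) and 44 (2007).

\bibitem[Zh]{Zh} Z. Zhuang, \emph{Optimal destabilizing centers and equivariant K-stability}, arXiv:2004.09413.

\end{thebibliography}

\end{document}
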